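\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\calA{\mathcal{A}}
\def\calB{\mathcal{B}}
\def\calI{\mathcal{I}}
\def\calM{\mathcal{M}}
\def\calO{\mathcal{O}}
\def\calS{\mathcal{S}}
\def\bfN{\mathbf{N}}
\def\bfT{\mathbf{T}}
\def\bfY{\mathbf{Y}}
\def\bfi{\mathbf{i}}
\def\bfn{\mathbf{n}}
\def\gr{\operatorname{gr}}
\def\Eu{\operatorname{Eu}}
\def\Sym{\operatorname{Sym}}
\def\Hom{\operatorname{Hom}}
\def\Diff{\operatorname{\mathsf{Diff}}}

\begin{document}

\title[Generators and relations for Coulomb branches]{Quivers with Involutions: Generators and Relations for Coulomb Branches}
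\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a quiver with involution, Shen, Su and Xiong constructed a homomorphism from a shifted twisted Yangian to a quantized Coulomb branch algebra. We prove that it is surjective, and we determine its kernel. In diagonal type this gives the conjectured presentation of truncated shifted Yangians, for every simply-laced quiver. Under a dominance condition, we also identify the Coulomb branch with a component of a fixed-point locus in the Coulomb branch of an ordinary quiver gauge theory.
\end{abstract}

\maketitle

\section{Introduction}

Truncated shifted Yangians were introduced by Kamnitzer, Webster, Weekes and Yacobi \cite{KWWY14} in order to quantize slices in the affine Grassmannian. They are the images of shifted Yangians in algebras of difference operators. These images lie in the quantized Coulomb branch algebras of quiver gauge theories \cite[Appendix B]{BFN19}, and Weekes \cite{We19} proved that they are the whole algebras when $\hbar=1$. The kernel is conjectured to be generated by elements of the Cartan subalgebra; see \cite[Remark B.21]{BFN19} and \cite{KPW20}. In type $A$ with dominant shift, this follows from the reducedness theorem of \cite{KMWY18}.

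A twisted version of this picture was proposed by Lu, Wang and Weekes \cite{LWWa,LWWb}, based on the Drinfeld presentation of twisted Yangians \cite{LZ24}. Let $Q$ be a simply-laced quiver with an arrow-reversing involution $\tau$ that fixes no vertex, and let $V,W$ be the gauge and framing spaces. Shen, Su and Xiong \cite{SSX25} considered the quantized Coulomb branch algebra $\calA_\hbar$ of the $\tau$-fixed part of the quiver gauge theory. Their main theorem gives a homomorphism
$$\Psi\colon\bfY\longrightarrow\calA_\hbar[\hbar^{-1}]$$
from a shifted twisted Yangian. They expected $\Psi$ to be surjective over $\CC(\hbar)$, and observed that the proof in \cite{We19} does not carry over directly.

We determine both the image and the kernel of $\Psi$. Let $\calI\subset\bfY$ be the \emph{truncation ideal}, generated by the elements of the Cartan subalgebra that $\Psi$ kills. Let $V_i(u)$ be the equivariant Chern polynomial of $V_i$. We say that $(Q,\tau)$ has \emph{diagonal type} if no vertex $i$ lies in the same connected component as $\tau i$.

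\begin{theo}[Theorems \ref{thm:surj}, \ref{thm:int} and \ref{thm:ker}]\label{thm:A}
For every $(Q,\tau)$ as above, the following hold.
\begin{enumerate}
\item The map $\Psi$ is surjective. In type $\mathrm{AIII}_{2n}$ it maps an explicit $\CC[\hbar]$-form of $\bfY$ onto $\calA_\hbar$.
\item The ideal $\ker\Psi/\calI$ consists of the elements of $\bfY/\calI$ killed by a product of elements $V_i(m\hbar/4)$, where $m\in\ZZ$ has the parity of the length of a walk from $i$ to $\tau i$.
\item We have $\ker\Psi=\calI$ for all $V,W$ if and only if $(Q,\tau)$ has diagonal type.
\end{enumerate}
\end{theo}

In diagonal type $\bfY$ is an ordinary shifted Yangian. Part (3) therefore proves the conjecture on the kernel recalled above, for all simply-laced quivers and all shifts. It also shows that the literal twisted analogue of that conjecture fails for every other $(Q,\tau)$.

Our second result concerns the Coulomb branch $\calM$ itself. Lu, Wang and Weekes conjecture that for ADE Satake diagrams it is the normalization of a top-dimensional component of a fixed-point locus in an affine Grassmannian slice \cite{LWWa}. Put $w_i=\dim W_i$, and let $(c_{ij})$ be the Cartan matrix of $Q$.

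\begin{theo}[Theorem \ref{thm:fix}]\label{thm:B}
Assume that $w_i':=w_i+w_{\tau i}+c_{i,\tau i}\geq0$ for all $i$. Then $\calM$ is isomorphic to an irreducible component of the fixed locus of an involution on the Coulomb branch of the ordinary quiver gauge theory $(Q,V,W')$, where $\dim W'_i=w'_i$.
\end{theo}

Here $Q$ need not be a Dynkin quiver, and no normalization is needed.

Let us explain the proofs. The cocharacters $(1,\dots,1,0,\dots,0,-1,\dots,-1)$ take over the role that minuscule cocharacters play for ordinary quivers. Their monopole operators have lower terms. We filter difference operators by the $\ell^1$-norm of the cocharacter, so that only leading terms have to be produced, and the Nullstellensatz produces them. For the kernel, we bound the fibres of $\gr(\bfY/\calI)$ over the Gelfand--Tsetlin subalgebra by a straightening algorithm. The bound equals the rank of $\gr\calA_\hbar$ away from the hypersurfaces $V_i(m\hbar/4)=0$.

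Several ingredients come from earlier work. Proposition \ref{prop:gen} adapts the generation argument of \cite[Section 6]{BFN18} and \cite{FT19,We19}. In the untwisted case, minuscule monopole operators were written as shuffle elements in \cite{FT19}; see also \cite{JN26}. Theorem \ref{thm:int} rests on a shuffle theorem of Tsymbaliuk \cite{Ts20}. Our filtration of $\bfY$ is used in \cite{LWWb}, and ordering variables by real part is familiar from \cite{KTWWY19}. The straightening is in the spirit of Lyndon words \cite{Le04} and of Negu\c{t}'s treatment of wheel conditions \cite{Ne22}. The reduction to codimension one in Section \ref{sec:fix} follows \cite[Section 5]{BFN18}.

The homomorphism of \cite{SSX25} has since been extended to symmetric squares \cite{Wa26}, to orthosymplectic quivers \cite{SSX26} and to $K$-theory \cite{SSWX26}, and weight modules over truncated shifted twisted Yangians are studied in \cite{SSoX26}. To our knowledge, the surjectivity and the kernel have remained open. Our description of both also covers \cite{Wa26}; see Remark \ref{rem:sym}.

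Some questions are left open. Outside diagonal type we describe the kernel as a saturation, and we do not give a list of generators. We do not study the other components of the fixed locus in Theorem \ref{thm:B}, so we do not prove that ours has maximal dimension. Fixed vertices and $K$-theory are not treated.

\section{Coulomb branches of cotangent type}\label{sec:coulomb}

\subsection{Quivers with involution}
Let $Q$ be a finite quiver with vertex set $I$, with no loops and at most one arrow between any two vertices. We write $i\to j$ for an arrow and $i\sim j$ for adjacency. Walks ignore the orientation. Let $\tau$ be a fixed-point-free involution of $I$ such that $i\to j$ if and only if $\tau j\to\tau i$. Choose a set $I^+$ of representatives of its orbits.

Fix spaces $V_i,W_i$ of dimensions $v_i,w_i$, with $V_{\tau i}=V_i^*$. The gauge and flavor groups are $G=\prod_{i\in I^+}GL(V_i)$ and $G_W=\prod_{i\in I}GL(W_i)$. The representation $\bfN$ is the direct sum of
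\begin{itemize}
\item one copy of $\Hom(V_i,V_j)$ for each pair $\{i\to j,\ \tau j\to\tau i\}$ of distinct arrows;
\item $\wedge^2V_{\tau i}$ for each arrow $i\to\tau i$;
\item $\Hom(W_i,V_i)$ for each $i\in I$.
\end{itemize}

Let $\Omega=\{(i,r):i\in I,\ 1\le r\le v_i\}$. An element $a=(i,r)$ has \emph{color} $i$, and we put $\bar a=(\tau i,r)$. For elements of any colored set, $a\equiv b$ means that the colors are equal, and $a\to b$ and $a\sim b$ refer to the colors. The \emph{type} $\bfn\in\ZZ_{\ge0}^I$ of a colored set records the number of elements of each color, and $|\bfn|$ is their total.

The equivariant parameters of $G$ are $x_a$ $(a\in\Omega)$, with $x_{\bar a}=-x_a$. Those of $G_W$ are $w_{i,k}$. A cocharacter of the maximal torus $T\subset G$ is a vector $\lambda\in\ZZ^\Omega$ with $\lambda_{\bar a}=-\lambda_a$. Let $\epsilon_a$ have entries $1$ at $a$, $-1$ at $\bar a$ and $0$ elsewhere. The roots of $G$ are the $x_b-x_a$ with $a\equiv b$ and $a\ne b$. The weights of $\bfN$ are
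$$x_b-x_a\quad(a\to b,\ b\neq\bar a),\qquad x_{i,r}-w_{i,k}.$$
In both lists the pairs $(a,b)$ and $(\bar b,\bar a)$ are counted together once.

\subsection{The BFN Coulomb branch}
Let $\Sigma$ be the Weyl group of $G$, and put
$$R=H^*_{G_W}(\mathsf{pt})[\hbar],\qquad P=R[x_a:a\in\Omega],\qquad\Gamma=P^\Sigma.$$
The Gelfand--Tsetlin algebra $\Gamma$ is generated over $R$ by the coefficients of $V_i(u)=\prod_r(u-x_{i,r})$. We also put $W_i(u)=\prod_k(u-w_{i,k})$. The difference algebra is $\Diff=\bigoplus_\lambda\operatorname{Frac}(P)d_\lambda$, with $d_\lambda d_\nu=d_{\lambda+\nu}$ and $d_\lambda x_a=(x_a+\lambda_a\hbar)d_\lambda$. Letting $\chi$ run over the weights of $\bfN$ and $\alpha$ over the roots, define
\begin{equation}\label{eq:r}
\Eu_\lambda=\prod_\chi\prod_{0\le k<-\langle\lambda,\chi\rangle}\bigl(\chi-(k+\tfrac12)\hbar\bigr),\qquad
r_\lambda=\frac{\Eu_\lambda}{\prod_\alpha\prod_{0\le k<\langle\lambda,\alpha\rangle}(\alpha+k\hbar)}\,d_\lambda,
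\end{equation}
and put $y_a=r_{\epsilon_a}$. It follows from the definition that
\begin{equation}\label{eq:rr}
r_\lambda r_\nu=r_{\lambda+\nu}\quad\text{if no root or weight takes values of opposite signs on $\lambda$ and $\nu$.}
\end{equation}
For $f\in P^{\Sigma_\lambda}$ put $M_\lambda(f)=\sum_{s\in\Sigma/\Sigma_\lambda}s(f)\,r_{s\lambda}$.

Let $\calA_\hbar$ be the quantized Coulomb branch algebra of $(G,\bfN)$ with flavor group $G_W$. We use the following facts from \cite[Sections 5 and 6]{BFN18}; see also \cite[Section 2.1]{SSX25}. The quotient $\calA_\hbar/\hbar\calA_\hbar$ is commutative. The algebra $\calA_\hbar$ embeds in $\Diff^\Sigma$, and it has a basis as a left $\Gamma$-module consisting of elements
\begin{equation}\label{eq:basis}
M_\lambda(f)+\text{lower terms}.
\end{equation}
Here $\lambda$ is dominant, $f$ runs over a $\Gamma$-basis of $P^{\Sigma_\lambda}$, and the lower terms involve only $d_\nu$ with $\nu$ conjugate to a dominant cocharacter smaller than $\lambda$.

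We put $\calA=\calA_\hbar[\hbar^{-1}]$. Setting $\hbar$ and the $w_{i,k}$ equal to zero gives the coordinate ring $\calA_0$ of the Coulomb branch $\calM$. The embedding and the basis persist for $\calA_0$, since no root or weight specializes to zero.

\subsection{Monopole operators}
Put $|\lambda|=\frac12\sum_a|\lambda_a|$ and $\|\lambda\|^2=\frac12\sum_a\lambda_a^2$. The \emph{size} of $\lambda$ is the pair $(|\lambda|,\|\lambda\|)$, ordered lexicographically. By convexity, the lower terms in \eqref{eq:basis} have smaller size than $\lambda$. So an element of $\calA_\hbar$ that involves only $d_\nu$ below a given size is a combination of basis elements below that size.

Let $F_n\subset\Diff$ be spanned by the $d_\lambda$ with $|\lambda|\le n$, and let $F_n\calA_\hbar=F_n\cap\calA_\hbar$. These are algebra filtrations, and
\begin{equation}\label{eq:rank}
\gr_n\calA_\hbar\text{ is a free left $\Gamma$-module of rank }N_n:=\#\{\lambda:|\lambda|=n\}.
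\end{equation}

Call $S\subset\Omega$ \emph{isotropic} if $S\cap\bar S=\emptyset$, and put $\epsilon_S=\sum_{a\in S}\epsilon_a$. Let $\Lambda_\bfn$ be the ring of complex polynomials in a colored set of variables of type $\bfn$ that are symmetric in each color. For $f\in\Lambda_\bfn$ define
$$C_\bfn(f)=\sum_{S\text{ isotropic of type }\bfn}f(x_S)\,r_{\epsilon_S}\in F_{|\bfn|}.$$
This operator need not belong to $\calA_\hbar$.

\begin{prop}\label{prop:gen}
Let $\calB_0\subset\calB_1\subset\cdots$ be subspaces with $\calB_0=\Gamma$, $\calB_n\subset F_n\calA_\hbar$ and $\calB_m\calB_n\subset\calB_{m+n}$. Suppose that $C_\bfn(f)\in\calB_{|\bfn|}+F_{|\bfn|-1}$ for all $\bfn$ and $f$. Then $\calB_n=F_n\calA_\hbar$ for all $n$. The same holds for $\calA$ and for $\calA_0$, with $\Gamma$ localized or specialized accordingly.
\end{prop}

\begin{proof}
We show by induction on size that the basis elements \eqref{eq:basis} lie in $\calB_{|\lambda|}$. Let $S_k=\{a:\lambda_a\ge k\}$ for $1\le k\le m=\max_a\lambda_a$, and let $\bfn_k$ be the type of $S_k$. Then $\lambda=\sum_k\epsilon_{S_k}$ and $|\lambda|=\sum_k|\bfn_k|$. The entries of each $\epsilon_{S_k}$ are an odd nondecreasing function of the entries of $\lambda$. Every root or weight pairs with $\lambda$ as $\lambda_b-\lambda_a$ or as $\lambda_a$. Hence $r_{\epsilon_{S_1}}\cdots r_{\epsilon_{S_m}}=r_\lambda$ by \eqref{eq:rr}.

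Expand $C_{\bfn_1}(f_1)\cdots C_{\bfn_m}(f_m)$ as a sum over tuples $(S'_1,\dots,S'_m)$. For $k<l$, the inner product of $\epsilon_{S'_k}$ and $\epsilon_{S'_l}$ is at most $\#S'_l$, with equality exactly when $S'_k\supset S'_l$. So a tuple that is not nested contributes a multiple of $d_\nu$ with $|\nu|\le|\lambda|$ and $\|\nu\|<\|\lambda\|$. The nested tuples form the orbit of $(S_1,\dots,S_m)$, and they contribute
$$M_\lambda\Bigl(\prod_kf_k\bigl(x_{S_k}+(k-1)\hbar\bigr)\Bigr).$$

The $\Gamma$-span of the polynomials appearing here is a ring. It contains the power sums in each color of each $S_k$ and of $\Omega$. Taking differences and using $x_{\bar a}=-x_a$, it contains those of each level set of $\lambda$. It is therefore $P^{\Sigma_\lambda}$. By the hypothesis, each basis element \eqref{eq:basis} thus agrees with an element of $\calB_{|\lambda|}$ up to terms of smaller size. The difference lies in $\calB_{|\lambda|}$ by induction.
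\end{proof}

\section{Shifted twisted Yangians}\label{sec:yangian}

Consider the rational functions
\begin{equation}\label{eq:H}
H_i(u)=\pm(2u)^{c_{i,\tau i}}\,W_i(-u)W_{\tau i}(u)\,\frac{\prod_{j\sim i}V_j(-u)}{V_i(-u+\frac\hbar2)V_i(-u-\frac\hbar2)}.
\end{equation}
The signs are those of \cite[Section 4]{SSX25}. They satisfy $H_{\tau i}(u)=H_i(-u)$, and their values will not matter. Rational functions of $u$ are expanded in $u^{-1}$, and $F(u)^\circ$ denotes the part of $F(u)$ with negative exponents. Write the leading term of $H_i(u)$ as $\hbar\zeta_iu^{\mu_i}$.

\begin{defin}[{\cite[Definition 3.1]{SSX25}}]
The shifted twisted Yangian $\bfY$ is the $R[\hbar^{-1}]$-algebra with generators $h_{i,r}$ and $b_{i,s}$ $(i\in I,\ r\in\ZZ,\ s\ge0)$, where $h_{i,r}=0$ for $r<-\mu_i-1$ and $h_{i,-\mu_i-1}=\zeta_i$. With $\{x,y\}=xy+yx$, the relations are
\begin{align}
&[h_{i,r},h_{j,s}]=0,\qquad h_{i,r}=(-1)^{r+1}h_{\tau i,r},\label{eq:hh}\\
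&[h_{i,r+2},b_{j,s}]-[h_{i,r},b_{j,s+2}]=\tfrac{c_{ij}-c_{\tau i,j}}2\hbar\{h_{i,r+1},b_{j,s}\}\label{eq:hb}\\
&\hspace{3cm}+\tfrac{c_{ij}+c_{\tau i,j}}2\hbar\{h_{i,r},b_{j,s+1}\}+\tfrac{c_{ij}c_{\tau i,j}}4\hbar^2[h_{i,r},b_{j,s}],\notag\\
&[b_{i,r+1},b_{j,s}]-[b_{i,r},b_{j,s+1}]=\tfrac{c_{ij}}2\hbar\{b_{i,r},b_{j,s}\}-2\delta_{\tau i,j}(-1)^rh_{j,r+s+1},\label{eq:bb}\\
&[b_{i,r},b_{j,s}]=\delta_{\tau i,j}(-1)^rh_{j,r+s}\qquad(c_{ij}=0),\label{eq:bb0}\\
&\Sym_{k_1,k_2}[b_{i,k_1},[b_{i,k_2},b_{j,r}]]\label{eq:serre}\\
&\hspace{1.5cm}=\tfrac43\delta_{\tau i,j}\Sym_{k_1,k_2}(-1)^{k_1}\sum_{p\ge0}3^{-p}[b_{i,k_2+p},h_{j,k_1+r-p}]\qquad(c_{ij}=-1).\notag
\end{align}
\end{defin}

Extending scalars to $\CC(\hbar)$ gives the algebra $\bfY^\tau_\mu(\mathfrak g_Q)\otimes H^*_{G_W}(\mathsf{pt})$ of \cite{SSX25}. Put $h_i(u)=\hbar\sum_rh_{i,r}u^{-r-1}$.

\begin{theo}[{\cite[Theorems 4.2 and 4.3]{SSX25}}]
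There are signs $\varepsilon_i$ and an $R[\hbar^{-1}]$-algebra homomorphism $\Psi\colon\bfY\to\calA$ with
$$\Psi(h_i(u))=H_i(u),\qquad\Psi(b_{i,s})=\varepsilon_i\hbar^{-1}\sum_r(-x_{i,r}-\tfrac\hbar2)^s\,y_{i,r}.$$
\end{theo}

Let $\bfY^0$ be the subalgebra generated by the $h_{i,r}$, and let $\bfY_n$ be the span of the monomials with at most $n$ factors $b_{i,s}$. For a polynomial $f(z)$, define $b_i[f]$ linearly by $b_i[(-z-\frac\hbar2)^s]=\varepsilon_i\hbar b_{i,s}$. Then
$$\Psi(b_i[f])=\sum_rf(x_{i,r})\,y_{i,r}.$$
For $\bfi\in I^n$ put $b_\bfi[f_1(z_1)\cdots f_n(z_n)]=b_{i_1}[f_1]\cdots b_{i_n}[f_n]$. We extend this to $g\in\bfY^0[z_1,\dots,z_n]$, always placing the coefficients of $g$ on the left.

\begin{defin}
The \emph{truncation ideal} $\calI$ is the two-sided ideal generated by $\bfY^0\cap\ker\Psi$. We put $\bfT=\bfY/\calI$, and denote the image of $\bfY_n$ by $\bfT_n$.
\end{defin}

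\begin{lem}\label{lem:cartan}
We have $\Psi(\bfY^0)=\Gamma[\hbar^{-1}]$, so that $\bfT_0=\Gamma[\hbar^{-1}]$. In $\bfT$,
\begin{equation}\label{eq:bV}
b_j[f]\,V_i(u)=b_j[f\,V_i(u)\rho_{ij}(u,z)],\qquad
\rho_{ij}(u,z)=\Bigl(\frac{u-z-\hbar}{u-z}\Bigr)^{\delta_{ij}}\Bigl(\frac{u+z+\hbar}{u+z}\Bigr)^{\delta_{\tau i,j}}.
\end{equation}
If $(c_{ij})$ is invertible, the coefficients of the $H_i(u)$ generate $\Gamma$ over $R$.
\end{lem}

\begin{proof}
For a Laurent series $F$ in $u^{-1}$ with invertible leading coefficient, write $F'/F=\sum_kp_ku^{-k-1}$ and put $L(F)=\sum_kp_kt^k/k!$. Then $L$ turns products into sums, $L(u-x)=e^{xt}$, and $L(F(u+c))=e^{-ct}L(F)$. The coefficients of a monic $F$ are polynomials in those of $L(F)$.

Put $k_i(u)=h_i(-u)/\bigl(u^{c_{i,\tau i}}W_i(u)W_{\tau i}(-u)\bigr)$. Let $C(t)$ be the Cartan matrix with its diagonal entries replaced by $2\cosh(\hbar t/2)$. By \eqref{eq:H},
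$$\Psi(L(k_i))=-\sum_jC_{ij}(t)L(V_j).$$
The determinant of $C(t)$ is a monic polynomial in $2\cosh(\hbar t/2)$. Hence $C(t)$ is invertible over $\CC(\!(\hbar t)\!)$, and over $\CC[[\hbar t]]$ if $(c_{ij})$ is invertible. The series $\pi_i=-\sum_j(C(t)^{-1})_{ij}L(k_j)\in\bfY^0(\!(t)\!)$ satisfies $\Psi(\pi_i)=L(V_i)$. This proves the first and last assertions.

With $v=-z-\frac\hbar2$, $c=c_{ij}\frac\hbar2$ and $c'=c_{\tau i,j}\frac\hbar2$, relation \eqref{eq:hb} reads
$$h_i(u)\,b_j[(u-v-c)(u+v+c')f]=b_j[(u-v+c)(u+v-c')f]\,h_i(u).$$
Inserting the possible values $2,-1,0$ of $c_{ij}$ and $c_{\tau i,j}$, this is equivalent to
\begin{equation}\label{eq:bk}
b_j[f]\,k_i(u)=b_j\Bigl[f\,k_i(u)\,\frac{\prod_{l\sim i}\rho_{lj}(u,z)}{\rho_{ij}(u+\frac\hbar2,z)\,\rho_{ij}(u-\frac\hbar2,z)}\Bigr].
\end{equation}
The pairs $(\gamma,\gamma')\in\bfY^0\times\bfY^0[z]$ with $b_j[f]\gamma=b_j[f\gamma']$ for all $f$ form a subalgebra. Applying $L$ and then $-C(t)^{-1}$ to the pairs given by \eqref{eq:bk}, we see that it contains the coefficients of $(\pi_i,\pi_i+L(\rho_{ij}))$. Since $\pi_i=L(V_i)$ in $\bfT$, we obtain \eqref{eq:bV}.
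\end{proof}

Insert the polynomial $V_i(u)$ after the $k$-th factor of $b_\bfi[g]$ and move it to the left by \eqref{eq:bV}. This gives the following relations in $\bfT$, for all $g$, $i$ and $k$:
\begin{equation}\label{eq:cyc}
b_\bfi\bigl[g\cdot V_i^{(k)}(u)^\circ\bigr]=0,\qquad V_i^{(k)}(u):=V_i(u)\prod_{p\le k}\rho_{i,i_p}(u,z_p).
\end{equation}

\begin{lem}\label{lem:finite}
Let $K_\bfi\subset\bfT_0[z_1,\dots,z_n]$ be the ideal generated by the coefficients of all the $V_i^{(k)}(u)^\circ$. Then $V_{i_1}(z_1)\in K_\bfi$, and $\bfT_0[z_1,\dots,z_n]/K_\bfi$ is finite over $\bfT_0$. Consequently $\gr_n\bfT$ is a finitely generated left $\bfT_0$-module.
\end{lem}

\begin{proof}
Take $i=i_k$. Modulo $K_\bfi$, the series $V_i^{(k-1)}(u)$ is a monic polynomial with coefficients in $\bfT_0[z_1,\dots,z_{k-1}]$. The coefficient of $u^{-1}$ in $V_i^{(k)}(u)=V_i^{(k-1)}(u)(1-\frac{\hbar}{u-z_k})$ is then $-\hbar V_i^{(k-1)}(z_k)$. So each $z_k$ is integral over the preceding variables. By \eqref{eq:bV}, the elements $b_\bfi[g]$ with $\bfi\in I^n$ span $\gr_n\bfT$.
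\end{proof}

\section{Main Results}\label{sec:main}

In this section we state the results and prove the two surjectivity theorems.

\begin{theo}\label{thm:surj}
We have $\Psi(\bfY_n)=F_n\calA$ for every $n$. In particular, $\Psi$ is surjective.
\end{theo}

\begin{theo}\label{thm:int}
Let $Q$ have type $A_{2n}$, with vertices $1,\dots,2n$ and $\tau i=2n+1-i$. Then $\Psi$ maps onto $\calA_\hbar$ the $R$-subalgebra generated by the elements $\hbar h_{i,r}$ and
\begin{equation}\label{eq:rootvec}
\hbar\,[\cdots[[b_{i,s},b_{i+1,0}],b_{i+2,0}],\dots,b_{j,0}]\qquad(i\le j,\ s\ge0).
\end{equation}
\end{theo}

Let $\calS\subset\Gamma$ be the multiplicative set generated by the elements $V_i(m\hbar/4)$, where $m\in\ZZ$ is congruent modulo $2$ to the length of some walk from $i$ to $\tau i$. In diagonal type $\calS=\{1\}$.

\begin{theo}\label{thm:ker}
\begin{enumerate}
\item The kernel of $\bfT\to\calA$ is $\{t\in\bfT:st=0\text{ for some }s\in\calS\}$. In particular, $\bfT\cong\calA$ in diagonal type.
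\item If $(Q,\tau)$ is not of diagonal type, then $\bfT\to\calA$ fails to be injective for some $V$ and $W$.
\end{enumerate}
\end{theo}

This is proved in Sections \ref{sec:rel1} and \ref{sec:rel2}. In diagonal type, choose $I^+$ to be a union of connected components, and take $W_i=0$ for $i\notin I^+$. Then $\bfY$ is the shifted Yangian of the quiver on $I^+$, and $\Psi$ is the map of \cite[Appendix B]{BFN19}, up to rescaling the generators and an affine change of $u$. In finite type, $\bfY^0$ is generated by the elements $A_i^{(r)}$ $(i\in I^+,\ r\ge1)$ defined there. Those with $r\le v_i$ have algebraically independent images, and the others map to zero. So the latter generate $\calI$, and we obtain the following.

\begin{cor}
In type ADE, with $\hbar$ inverted or set to $1$, every truncated shifted Yangian is the quotient of the shifted Yangian by the two-sided ideal generated by the $A_i^{(r)}$ with $r>v_i$. This remains true after any specialization of the flavor parameters.
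\end{cor}

For the last statement, put $w'_i=w_i+w_{\tau i}+c_{i,\tau i}$ and assume that $w'_i\ge0$ for all $i$. Let $\widetilde\calM$ be the Coulomb branch of $\prod_{i\in I}GL(V_i)$ acting on $\bigoplus_{i\to j}\Hom(V_i,V_j)\oplus\bigoplus_i\Hom(\CC^{w'_i},V_i)$. In type ADE it is a generalized affine Grassmannian slice \cite[Theorem 3.10]{BFN19}.

\begin{theo}\label{thm:fix}
There is a closed embedding $\calM\hookrightarrow\widetilde\calM$ whose image is an irreducible component of the fixed locus of the involution $\sigma$ defined in \eqref{eq:sigma}.
\end{theo}

This is proved in Section \ref{sec:fix}.

\subsection{Proof of Theorem \ref{thm:surj}}
Let $Z$ be a colored set of type $\bfn$, with $n=|\bfn|$ elements and variables $z_p$ $(p\in Z)$. For a total order $\prec$ on $Z$, write $b_\prec[g]$ for the element $b_\bfi[g]$ obtained by listing $Z$ in that order. Put
$$\Delta_\prec=\prod_{p\prec q,\ p\equiv q}(z_p-z_q)(z_q-z_p-\hbar),\qquad
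\theta_\prec=\prod_{p\to q,\ p\prec q}(z_q-z_p-\tfrac\hbar2)\prod_{p\to q,\ q\prec p}(z_q-z_p+\tfrac\hbar2).$$

\begin{lem}\label{lem:word}
For $g\in\CC[\hbar^{\pm1}][z_p:p\in Z]$ we have
$$\Psi(b_\prec[g\Delta_\prec])\in\sum_\phi(g\theta_\prec)\big|_{z_p=x_{\phi(p)}}\,r_{\epsilon_{\phi(Z)}}+F_{n-1},$$
where $\phi$ runs over the color-preserving injections $Z\to\Omega$ with isotropic image.
\end{lem}

\begin{proof}
The left side expands as a sum over all color-preserving maps $\phi$. If the image $S$ of $\phi$ is not isotropic, the term lies in $F_{n-1}$. Otherwise $z_q$ is evaluated at $x_{\phi(q)}+k\hbar$, where $k$ is the number of $p\prec q$ with $\phi(p)=\phi(q)$. So $\Delta_\prec$ kills the term unless $\phi$ is injective.

For injective $\phi$, we compare the ordered product of the $y_{\phi(p)}$ with $r_{\epsilon_S}$, one root or weight $\chi$ at a time. At most two of the numbers $\langle\epsilon_a,\chi\rangle$, $a\in S$, are nonzero. The two contributions of $\chi$ agree unless these numbers have opposite signs, that is, unless $\chi=x_b-x_a$ with $a,b\in S$. Such a $\chi$ contributes $1$ to $r_{\epsilon_S}$.

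If it is a weight, then $a\to b$. It contributes $x_b-x_a-\frac\hbar2$ to the product when $y_a$ comes first, and $x_b-x_a+\frac\hbar2$ otherwise. If $a\equiv b$ and $y_a$ comes first, the two roots $\pm(x_a-x_b)$ contribute the inverse of $(x_a-x_b)(x_b-x_a-\hbar)$. Hence
\begin{equation}\label{eq:prod}
\prod^{\prec}_{p\in Z}y_{\phi(p)}=\frac{\theta_\prec}{\Delta_\prec}\Big|_{z_p=x_{\phi(p)}}\,r_{\epsilon_S},
\end{equation}
and the lemma follows.
\end{proof}

Each factor of $\theta_\prec$ has the form $\pm(z_p-z_q+\frac\hbar2)$ with $p\prec q$. Given a point of $\CC^Z$ and a nonzero value of $\hbar$, order $Z$ so that $\operatorname{Re}(z_p/\hbar)$ is weakly decreasing. Then $\theta_\prec$ does not vanish there. By the Nullstellensatz, there are $g_\prec\in\CC[\hbar^{\pm1}][z_p]$ with $\sum_\prec g_\prec\theta_\prec=1$. For $f\in\Lambda_\bfn$ put
\begin{equation}\label{eq:m}
m_\bfn(f)=\frac1{\prod_in_i!}\sum_\prec b_\prec[fg_\prec\Delta_\prec]\in\bfY_n.
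\end{equation}
Lemma \ref{lem:word} gives $\Psi(m_\bfn(f))\in C_\bfn(f)+F_{n-1}$. The theorem now follows from Lemma \ref{lem:cartan} and Proposition \ref{prop:gen}, with $\calB_n=\Psi(\bfY_n)$.\qed

\subsection{Proof of Theorem \ref{thm:int}}
Let $\calB$ be the image of the subalgebra. It contains $\Gamma$ by Lemma \ref{lem:cartan}. It lies in $\calA_\hbar$, because commutators in $\calA_\hbar$ are divisible by $\hbar$.

Let $U$ be the $\CC[\hbar^{\pm1}]$-algebra generated by the $b_{i,s}$, subject to \eqref{eq:bb}--\eqref{eq:serre} with the terms containing $h$ deleted. This is the positive half of the Yangian of type $A_{2n}$, and $\Psi$ induces a homomorphism $U\to\gr\Diff$. We use the purely even case of the shuffle theorem in \cite[Section 3]{Ts20}, which says the following in our variables. On the part of $U$ of degree $\bfn$, the map
$$b_\prec[g]\longmapsto\Sym\Bigl(g\prod_{p\prec q}\Bigl(1+\frac{c_{pq}\hbar}{2(z_q-z_p)}\Bigr)\Bigr)$$
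is well defined and injective. Here $c_{pq}$ is the Cartan entry of the colors, and $\Sym$ symmetrizes in each color. Moreover, the $\CC[\hbar]$-subalgebra generated by the elements \eqref{eq:rootvec} maps, in degree $\bfn$, onto the set of functions $F/\prod_{p\to q}(z_q-z_p)$, where $F\in\Lambda_\bfn[\hbar]$ vanishes whenever
$$z_p=z_q+\tfrac\hbar2=z_{p'}+\hbar\qquad\text{for some }p\ne p'\text{ with }p\equiv p'\sim q.$$
(The factor $\hbar^{|\bfn|}$ in \cite[Definition 3.8]{Ts20} is absorbed in our definition of $b_i[f]$.)

Read the formula \eqref{eq:m} in $U$. Its image has numerator a constant multiple of
$$f\prod_{p\neq q,\ p\equiv q}(z_p-z_q+\hbar),$$
which satisfies the vanishing condition. So in $U$ the element $m_\bfn(f)$ is a noncommutative polynomial over $\CC[\hbar]$ in the elements \eqref{eq:rootvec}, homogeneous of degree $\bfn$. Evaluating that polynomial in $\calB$ gives an element of $C_\bfn(f)+F_{|\bfn|-1}$. Proposition \ref{prop:gen}, with $\calB_k=\calB\cap F_k$, completes the proof.\qed

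\begin{rem}\label{rem:sym}
Wang \cite{Wa26} constructs $\Psi$ with symmetric squares in place of exterior squares. This adds weights $2x_a$ to $\bfN$ and multiplies $H_i(u)$ by a polynomial in $u$ and $\hbar$. A weight $2x_a$ pairs nontrivially with $\epsilon_b$ for at most one $b$ in an isotropic set. The proofs of Theorem \ref{thm:surj} and Theorem \ref{thm:ker}(1) therefore apply to that homomorphism without change.
\end{rem}

\section{Relations (I): straightening}\label{sec:rel1}

Fix $n$ and a complex point $\xi$ of $\operatorname{Spec}\bfT_0$. In this section we find a spanning set for the fibre
$$E=\CC_\xi\otimes_{\bfT_0}\gr_n\bfT.$$
We regard $\hbar$ and the $x_a$ as complex numbers. The relations used below are homogeneous in $u,z_p,x_a,\hbar$, so we rescale and assume that $\hbar=1$.

\subsection{Local relations}
A \emph{letter} is a pair $(i,c)\in I\times\CC$. For a word $\omega=(i_1,c_1)\cdots(i_n,c_n)$, let $\calO_\omega$ be the local ring of $\CC^n$ at $(c_1,\dots,c_n)$. By Lemma \ref{lem:finite}, the map $g\mapsto b_\bfi[g]\in E$ factors through a finite-dimensional quotient of $\CC[z_1,\dots,z_n]$. This quotient is the product of its localizations. For $g\in\calO_\omega$, let $g\cdot\omega\in E$ be the image of the element equal to $g$ at $(c_1,\dots,c_n)$ and to $0$ at all other points. Put $E_\omega=\calO_\omega\cdot\omega$. Then $E=\sum_\omega E_\omega$, and only finitely many $E_\omega$ are nonzero.

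Each occurrence $p$ of a letter carries a variable $z_p$, which moves with it when a word is rearranged. We display only the consecutive letters that move. The terms containing $h$ in \eqref{eq:bb}--\eqref{eq:serre} vanish in $\gr\bfT$. So, for $p,p'$ of color $i$ and $q$ of color $j$,
\begin{align}
&(z_q-z_p-\tfrac{c_{ij}}2)\,g\cdot pq=(z_q-z_p+\tfrac{c_{ij}}2)\,g\cdot qp,\label{eq:R1}\\
&g\cdot pq=g\cdot qp&&(c_{ij}=0),\label{eq:R2}\\
&g\cdot(pp'q+p'pq-2pqp'-2p'qp+qpp'+qp'p)=0&&(c_{ij}=-1).\label{eq:R3}
\end{align}
These hold for all germs $g$, by the Chinese remainder theorem.

We say that $p=(i,c)$ \emph{obstructs} $q$ if $q=(i,c+1)$, or if $q=(j,c-\frac12)$ with $j\sim i$. For a group of consecutive equal letters put
$$\eta=\prod_{p<q}(z_q-z_p-1),\qquad\delta=\eta\prod_{p<q}(z_p-z_q),$$
where $p<q$ run over the positions in the group. Note that $\eta$ is a unit.

\begin{lem}\label{lem:moves}
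\begin{enumerate}
\item If $p$ does not obstruct $q$, then $E_{pq}\subset E_{qp}$.
\item For a group of consecutive equal letters in $\omega$, the map $g\mapsto g\eta\cdot\omega$ is alternating in the variables of the group. Every element of $E_\omega$ has the form $f\delta\cdot\omega$, with $f$ symmetric in these variables.
\item If $p=(i,c)$ and $p'=p''=(i,c+1)$, then $E_{pp'p''}\subset E_{p'pp''}$.
\item If $p=(i,c)$, $p'=(i,c+1)$ and $q=(j,c+\frac12)$ with $j\sim i$, then
$$E_{pp'q}\subset E_{p'qp}+E_{qpp'}+E_{qp'p}.$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) Either \eqref{eq:R2} applies, or the factor on the left of \eqref{eq:R1} is a unit.

(2) Let $p,q$ be equal adjacent letters, and let $s$ exchange their variables. Then \eqref{eq:R1} says that $(z_q-z_p-1)(g+sg)\cdot\omega=0$. The product of the remaining factors of $\eta$ is $s$-invariant, which gives the first claim. An antisymmetric germ is the Vandermonde product times a symmetric germ, which gives the second.

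(3) By (2), an element of $E_{pp'p''}$ can be written as
$$f\eta\,(z_{p'}-z_{p''})\cdot pp'p''=2f\eta\,(z_{p'}-z_p-1)\cdot pp'p'',$$
with $f$ symmetric in $z_{p'},z_{p''}$. Now apply \eqref{eq:R1}.

(4) By \eqref{eq:R1}, $g\cdot pqp'=g\kappa\cdot pp'q$, where $\kappa=(z_{p'}-z_q-\frac12)/(z_{p'}-z_q+\frac12)$ vanishes at the base point. By (1), $E_{p'pq}\subset E_{p'qp}$. So \eqref{eq:R3} shows that $(1-2\kappa)g\cdot pp'q$ lies in the stated sum, and $1-2\kappa$ is a unit.
\end{proof}

\subsection{Standard words}
Fix a total order on $I$, and order the letters $(i,c)$ lexicographically by $(\operatorname{Re}c,\operatorname{Im}c,i)$. The \emph{profile} of a word is the sequence whose $k$-th term is the smallest of its first $k$ letters. We compare profiles lexicographically. Let $E_{>\omega}$ be the sum of the $E_{\omega'}$ for which $\omega'$ has larger profile than $\omega$.

A \emph{block} of $\omega$ is a maximal segment on which the profile is constant. A block begins with its smallest letter, and the first letters of successive blocks decrease strictly. Rearranging a block preserves the profile if the first letter stays the same, and increases the profile otherwise.

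For $\ell=(i,c)$ put $\ell_k=(i,c+k)$. A word is \emph{standard} if each of its blocks has the form $\ell_0^{n_0}\ell_1^{n_1}\ell_2^{n_2}\cdots$ with $n_0\ge n_1\ge n_2\ge\cdots$.

\begin{lem}\label{lem:div}
Suppose that a block of $\omega$ begins with $\ell_0^{n_0}\cdots\ell_k^{n_k}$, where $k,n_0,n_k\ge1$. Put $D_m(u)=\prod_p(u-z_p+m)$, with $p$ running over the group $\ell_m^{n_m}$. Let $\delta$ belong to the group $\ell_k^{n_k}$, and let $f$ be symmetric in the variables of that group. Then
$$\kappa f\delta\cdot\omega\in E_{>\omega}\qquad\text{for every coefficient $\kappa$ of }\bigl(D_{k-1}(u)/D_k(u)\bigr)^\circ.$$
In particular, $E_\omega\subset E_{>\omega}$ if $n_k>n_{k-1}$.
\end{lem}

\begin{proof}
Let $t_1,\dots,t_{n_k}$ be the variables $z_p-k$ of the last group, in order, and let $q$ be its first letter. Then $D_{k-1}(t_1)=\prod_p(z_q-z_p-1)$, with $p$ running over $\ell_{k-1}^{n_{k-1}}$. In an element $gD_{k-1}(t_1)\cdot\omega$ we can therefore move $q$ across this group by \eqref{eq:R1}. The earlier letters of the block do not obstruct $q$, so we can move it to the front of the block. Thus the element lies in $E_{>\omega}$.

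Take $g=f\eta\,t_1^m\prod_{1<r<s}(t_r-t_s)$ with $m\geq0$, and antisymmetrize by Lemma \ref{lem:moves}(2). We get
$$\Bigl(\sum_r\frac{t_r^mD_{k-1}(t_r)}{\prod_{s\ne r}(t_r-t_s)}\Bigr)f\delta\cdot\omega\in E_{>\omega}.$$
By partial fractions, the sum is the coefficient of $u^{-m-1}$ in $D_{k-1}/D_k$. If $n_k>n_{k-1}$, one of these coefficients is $1$.
\end{proof}

\begin{prop}\label{prop:straight}
For every word $\omega$, either $E_\omega\subset E_{>\omega}$, or $E_\omega\subset E_{\omega'}$ for a standard word $\omega'$ with the same profile. Consequently
\begin{equation}\label{eq:bound}
\dim E\le\sum_{\omega\text{ standard}}\dim\,(E_\omega+E_{>\omega})/E_{>\omega}.
\end{equation}
\end{prop}

\begin{proof}
In a block with first letter $\ell$, call a letter \emph{foreign} if it is not one of $\ell_0,\ell_1,\dots$. A segment without foreign letters can be sorted into increasing order by Lemma \ref{lem:moves}(1), since $\ell_k$ does not obstruct $\ell_m$ for $m<k$. If no block has a foreign letter, sort every block. Either the result is standard, or the last assertion of Lemma \ref{lem:div} applies.

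Now suppose that a block with first letter $\ell=(i,c)$ has a foreign letter. We show that $E_{\omega'}\subset E_{>\omega}$ for every $\omega'$ obtained by rearranging this block. We use induction on the position of the first foreign letter $q$.

If the rearranged block does not begin with $\ell$, there is nothing to prove. This covers the base case. Otherwise, sort the letters before $q$, so that the block begins with $\ell_0^{n_0}\cdots\ell_k^{n_k}q$, where $n_0,n_k\ge1$. If $\ell_k$ does not obstruct $q$, move $q$ one step to the left and use induction.

If $\ell_k$ obstructs $q$, then $q=(j,c+k-\frac12)$ with $j\sim i$, because $q$ is foreign. Since $q>\ell$, we have $k\ge1$. If $n_{k-1}=0$, Lemma \ref{lem:div} applies. If $n_{k-1}>0$, apply Lemma \ref{lem:moves}(3) exactly $n_k-1$ times, moving the last $\ell_{k-1}$ to the right. We reach a word containing $\ell_{k-1}\ell_kq$. Lemma \ref{lem:moves}(4) expresses it through words in which $q$ stands further left, and induction applies.

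Filtering $E$ by the profile now gives \eqref{eq:bound}.
\end{proof}

\section{Relations (II): the kernel}\label{sec:rel2}

\subsection{The dimension of a fibre}
We keep the notation of Section \ref{sec:rel1}.

\begin{prop}\label{prop:fibre}
If no element of $\calS$ vanishes at $\xi$, then $\dim E\le N_n$.
\end{prop}

\begin{proof}
Call $(i,c)$ and $(j,c')$ \emph{equivalent} if there is a walk from $i$ to $j$ of some length $l\geq0$ with $c-c'\in\frac l2+\ZZ$. By \eqref{eq:R1} and \eqref{eq:R2}, adjacent inequivalent letters can be exchanged at the cost of a unit. The involution $\ell=(i,c)\mapsto\ell^*=(\tau i,-c)$ permutes the equivalence classes.

Suppose that $\omega$ contains a letter from a $*$-stable class. Move the first letter $(j,c)$ of this class to the front. It is equivalent to $(\tau j,-c)$, so $4c$ is an integer with the parity of the length of a walk from $j$ to $\tau j$. By hypothesis $V_j(c)\neq0$. So $V_j(z_1)$ is a unit, and $E_\omega=0$ by Lemma \ref{lem:finite}.

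Now let $\omega$ be a standard word with no such letter. Write its block beginning with $\ell$ as $\ell_0^{n_{\ell,0}}\ell_1^{n_{\ell,1}}\cdots$, and let $D_{\ell,k}(u)$ be the polynomials of Lemma \ref{lem:div} for that block. If there is no such block, put $n_{\ell,k}=0$ and $D_{\ell,k}=1$. Let $\mathfrak a\subset\calO_\omega$ be the ideal of all $\kappa$ such that $\kappa g\cdot\omega=0$ for every $g$. We claim that, for every $\ell=(i,c)$,
\begin{equation}\label{eq:divV}
D(u):=D_{\ell,0}(u)\,D_{\ell^*,0}(-u)\quad\text{divides}\quad V_i(u)\quad\text{in }(\calO_\omega/\mathfrak a)[u].
\end{equation}

We may assume that $D\ne1$, so that $\ell$ and $\ell^*$ are inequivalent. Each block of $\omega$ lies in a single class. Consider the blocks in the class of $\ell$ with first letter at least $\ell$, and the blocks in the class of $\ell^*$ with first letter at least $\ell^*$. They precede all other blocks in their classes. So they can be moved to the front of the word without changing $\mathfrak a$.

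Apply \eqref{eq:cyc} to this prefix. It says that $V_i(u)N(u)/(D(u)D'(u))$ is a polynomial modulo $\mathfrak a$, where $D'$ collects the remaining denominators. The numerator $N$ is the product of the $u-z_p-1$ for $p$ of color $i$ in the prefix, and of the $u+z_p+1$ for $p$ of color $\tau i$. By construction, the prefix contains neither $(i,c-1)$ nor $(\tau i,-c-1)$. Hence $N(c)$ is a unit, and $N$ is invertible in the local ring $\calO_\omega[u]/(D)$. This proves \eqref{eq:divV}.

Let $\calO^{\rm sym}\subset\calO_\omega$ consist of the germs symmetric in each group $\ell_k^{n_{\ell,k}}$, and let $\delta_\omega$ be the product of the factors $\delta$ of these groups. By Lemma \ref{lem:moves}(2), $f\mapsto f\delta_\omega\cdot\omega$ maps $\calO^{\rm sym}$ onto $(E_\omega+E_{>\omega})/E_{>\omega}$. By Lemma \ref{lem:div} and \eqref{eq:divV}, it kills the ideal $J$ defined by the conditions
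$$D_{\ell,k+1}\mid D_{\ell,k},\qquad D_{\ell,0}(u)D_{\ell^*,0}(-u)\mid V_i(u)\qquad(\ell=(i,c),\ k\ge0).$$

The ring $\calO^{\rm sym}$ is the local ring of the space of coefficients of the $D_{\ell,k}$, at the point $D_{\ell,k}=(u-c)^{n_{\ell,k}}$. So we may replace $V_i(u)$ by $(u-c)^m$, where $m$ is the multiplicity of the root $c$. Thus $\calO^{\rm sym}/J$ is a tensor product over the pairs $\{\ell,\ell^*\}$. Each factor is the ring of factorizations of $(u-c)^m$ into monic polynomials of degrees
$$n_{\ell,k}-n_{\ell,k+1},\qquad n_{\ell^*,k}-n_{\ell^*,k+1}\quad(k\ge0),\qquad m-n_{\ell,0}-n_{\ell^*,0}.$$
It is zero if the last number is negative. Otherwise it is the cohomology ring of a partial flag variety, and its dimension is the corresponding multinomial coefficient.

Therefore $\dim\calO^{\rm sym}/J$ is the number of cocharacters $\lambda$ such that
$$\#\{r:x_{i,r}=c,\ \lambda_{i,r}>k\}=n_{(i,c),k}\qquad\text{for all $(i,c)$ and all $k\ge0$}.$$
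Such a $\lambda$ has $|\lambda|=n$, and it determines the standard word $\omega$. Now \eqref{eq:bound} gives $\dim E\le N_n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ker}(1)}
By Theorem \ref{thm:surj} and \eqref{eq:rank}, the map $\gr_n\bfT\to\gr_n\calA$ is a surjection onto a free $\bfT_0$-module of rank $N_n$. Its kernel $\mathcal K_n$ is a direct summand, and is finitely generated by Lemma \ref{lem:finite}. By Proposition \ref{prop:fibre} and Nakayama's lemma, every complex point of the support of $\mathcal K_n$ is a zero of an element of $\calS$.

The set $\calS$ is countable, and an irreducible complex variety is not a countable union of proper closed subsets. So each component of the support lies in the zero set of one element of $\calS$. Hence $s_n\mathcal K_n=0$ for some $s_n\in\calS$.

If $t\in\bfT_n$ maps to zero in $\calA$, then $s_nt$ lies in $\bfT_{n-1}$ and also maps to zero. By induction, $t$ is killed by an element of $\calS$. The converse holds because $\calA$ is free over $\bfT_0$.\qed

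\subsection{Proof of Theorem \ref{thm:ker}(2)}
Among all walks joining a vertex to its image under $\tau$, choose one of minimal length, say $i_0,\dots,i_l=\tau i_0$. Extend it by $i_{k+l}=\tau i_k$ for $k\in\ZZ$. Every segment $i_k,\dots,i_{k+l}$ is a shortest path. So $i_0,\dots,i_{2l-1}$ are distinct, and only cyclically consecutive ones are adjacent. Take $v_i=1$ at these vertices and $v_i=0$ elsewhere. We abbreviate the index $(i_k,1)$ to $k$, and put $Z_k(u)=W_{i_k}(u)W_{\tau i_k}(-u)$.

The weights of $\bfN$ that involve $x_0$ are the framing weights and, if $l\ge2$, one weight $\pm(x_0-x_1)$ and one weight $\pm(x_0+x_{l-1})$. Using \eqref{eq:r} for each of them, we find
$$y_0y_1\cdots y_l=\gamma\,y_1\cdots y_{l-1},\qquad
\gamma=\pm Z_0(x_0+\tfrac\hbar2)(x_0-x_1+\tfrac\hbar2)(x_0+x_{l-1}+\tfrac{3\hbar}2),$$
where the last two factors are omitted if $l=1$. So the element
$$t=b_{i_0}[1]\,b_{i_1}[1]\cdots b_{i_l}[1]-\gamma\,b_{i_1}[1]\cdots b_{i_{l-1}}[1]\in\bfT$$
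maps to zero in $\calA$. For suitable $W$, we construct a right $\bfT$-module on which $t$ acts nontrivially.

Set $\hbar=1$ and $c=(l-2)/4$. Let $\xi^0$ be the point with $x_k=c-k/2$ for $0\le k<l$, and let $\xi^k=\xi^0+\epsilon_1+\dots+\epsilon_k$ for $0<k<l$. Choose $W$ and complex values of its parameters so that $Z_0(u)=u-c+\frac12$, and so that for $0<k<l$ the polynomial $Z_k$ vanishes at all the numbers $x_k(\xi^m)\pm\frac12$.

We have $x_0=c$ at every $\xi^m$. Also $x_{-1}=c+\frac12$ at $\xi^0$, and $x_1=c+\frac12$ at $\xi^m$ for $m\ge1$. So the denominators in \eqref{eq:H} cancel, and
\begin{equation}\label{eq:poly}
u^{-c_{i,\tau i}}H_i(u)\text{ is a polynomial at each $\xi^m$, for every $i\in I$.}
\end{equation}
On a space with basis $e_0,\dots,e_{l-1}$ define
$$e_k\,h_i(u)=H_i(u)|_{\xi^k}\,e_k,\qquad e_{k-1}\,b_{i_k}[f]=f(c-k/2)\,e_k\quad(0<k<l),$$
and let all other $e_k\,b_j[f]$ be zero.

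Relation \eqref{eq:hh} is clear. Relation \eqref{eq:hb} holds in the form \eqref{eq:bk}, because $\xi^k=\xi^{k-1}+\epsilon_k$ and $x_k(\xi^{k-1})=c-k/2$. The terms containing $h$ in \eqref{eq:bb} and \eqref{eq:bb0} act by zero, by \eqref{eq:poly}. The only nonzero products of two generators $b$ have colors $(i_k,i_{k+1})$. On these $z_2-z_1+\frac12$ vanishes, so \eqref{eq:bb} and \eqref{eq:bb0} hold. The left side of \eqref{eq:serre} acts by zero, since each of its terms repeats a color. Its right side is present only when $l=1$, and then every $b_{j,s}$ acts by zero.

We have thus defined a $\bfY$-module. The subalgebra $\bfY^0$ acts through $\Psi$, so it is a $\bfT$-module. Finally $\gamma(\xi^0)=\pm1$, so $e_0\,t=\pm e_{l-1}\neq0$.\qed

\section{Fixed-point loci}\label{sec:fix}

In this section we prove Theorem \ref{thm:fix}. Throughout, $\hbar$ and the flavor parameters are zero, and $P$, $\Gamma$, $\Diff$ are specialized accordingly.

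\subsection{The involution}
The theory defining $\widetilde\calM$ is the case $Q\sqcup Q^{\rm op}$ of Section \ref{sec:coulomb}, with framing on $Q$ only. It has independent variables $X_a$ $(a\in\Omega)$. Let $Y_a^\pm$ be its elements \eqref{eq:r} for plus and minus the $a$-th coordinate cocharacter. By \eqref{eq:prod}, the operators
$$M^\pm_\bfn(f)=\sum_{S\subset\Omega\text{ of type }\bfn}f(X_S)\,\varphi_S(X)\prod_{a\in S}Y_a^\pm,\qquad
\varphi_S=\frac{\prod_{a\ne b\in S,\ a\equiv b}(X_a-X_b)}{\prod_{a,b\in S,\ a\to b}(X_b-X_a)},$$
are minuscule monopole operators, so they lie in $\CC[\widetilde\calM]$. By \eqref{eq:rr}, each operator $C$ of this theory is a sum of products $M^+M^-$, modulo lower filtration. So Proposition \ref{prop:gen} recovers the known fact \cite{We19} that the $M^\pm_\bfn(f)$ and the symmetric polynomials in $X$ generate $\CC[\widetilde\calM]$.

For $a$ of color $i$, formula \eqref{eq:r} gives
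$$\kappa_a(X):=Y_a^+Y_a^-=\pm\frac{X_a^{w'_i}\prod_{b\sim a}(X_a-X_b)}{\prod_{b\equiv a,\,b\ne a}(X_a-X_b)^2},\qquad
y_ay_{\bar a}=\pm\frac{x_a^{w_i+w_{\tau i}}\prod_{b\sim a,\,b\ne\bar a}(x_a-x_b)}{\prod_{b\equiv a,\,b\ne a}(x_a-x_b)^2}.$$
Since $x_a-x_{\bar a}=2x_a$, these agree at $X=x$ up to a constant depending only on $i$. Rescale the $Y_a^-$ by these constants, so that $\kappa_a(x)=y_ay_{\bar a}$. The substitution $X_b\mapsto-X_{\bar b}$ sends $\kappa_a$ to a constant multiple of $\kappa_{\bar a}$. Evaluating at $X=x$ shows that the constant is $1$.

Let $\mathcal D$ be the ring generated by the $X_a$ and $Y_a^\pm$, with all $X_a$ and all $X_a-X_b$ $(a\ne b)$ inverted. We obtain an involution of $\mathcal D$,
\begin{equation}\label{eq:sigma}
\sigma(X_a)=-X_{\bar a},\qquad\sigma(Y_a^\pm)=Y^\mp_{\bar a}.
\end{equation}
It exchanges the families $M^+$ and $M^-$, so it defines an involution of $\widetilde\calM$. We also obtain a homomorphism
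$$\operatorname{res}\colon\mathcal D\to\Diff,\qquad X_a\mapsto x_a,\quad Y_a^+\mapsto y_a,\quad Y_a^-\mapsto y_{\bar a},$$
which satisfies $\operatorname{res}\circ\,\sigma=\operatorname{res}$.

\subsection{Regularity}
\begin{lem}\label{lem:reg}
We have $\operatorname{res}M^+_\bfn(f)\in\calA_0$.
\end{lem}

\begin{proof}
The basis \eqref{eq:basis} of $\calA_0$ is also a basis of $\Diff$ over $\operatorname{Frac}(P)$. Our element is $\Sigma$-invariant, and hence so are its coordinates in this basis. It suffices to show that they have no poles. So let $\alpha\in P$ be irreducible and let $O=P_{(\alpha)}$. We show that the element lies in the ring $O\calA_0$.

\emph{Case 1: $\alpha$ is not proportional to a root.} We have $\Eu_\lambda d_\lambda\in P\calA_0$ for every $\lambda$. Indeed, this is the class of the fibre over $z^\lambda$ in the $T$-equivariant homology of the BFN space, and that homology is $P\otimes_\Gamma\calA_0$ \cite[Section 5]{BFN18}. Roots are units in $O$. So it suffices to show that, for any $S\subset\Omega$ and $\lambda=\epsilon_S$, the function
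$$\prod_{a\in S}\Eu_{\epsilon_a}\Big/\prod_{a,b\in S,\ a\to b}(x_b-x_a)$$
is a polynomial multiple of $\Eu_\lambda$.

Let $s_a$ be the indicator function of $S$. A weight $x_b-x_a$, with $a\to b$ and $b\ne\bar a$, occurs in this function with exponent
$$s_a(1-s_b)+s_{\bar b}(1-s_{\bar a})\ \ge\ \max(0,\,s_a-s_b+s_{\bar b}-s_{\bar a})=\max(0,\lambda_a-\lambda_b).$$
The right side is its exponent in $\Eu_\lambda$. For $a$ of color $i$, the factor $x_a$ has the same exponent as in $\Eu_\lambda$ unless $a,\bar a\in S$. In that case $\lambda_a=0$, and the exponent is $w_i+w_{\tau i}+c_{i,\tau i}=w'_i\ge0$.

\emph{Case 2: $\alpha=x_a-x_b$ with $a\equiv b$.} The difference $x_c-x_{c'}$ of two distinct variables is a unit in $O$ unless $\{c,c'\}$ is $\{a,b\}$ or $\{\bar a,\bar b\}$. In particular, the denominators of the $\varphi_S(x)$ are units. The ring $O\calA_0$ contains $\sum_rg(x_{i,r})y_{i,r}$ for all $i$ and all $g\in O[z]$. By the Chinese remainder theorem it contains
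$$y_c\quad(c\notin\{a,b,\bar a,\bar b\}),\qquad g(x_a)y_a+g(x_b)y_b,\qquad g(x_{\bar a})y_{\bar a}+g(x_{\bar b})y_{\bar b}.$$
Taking $g$ linear, we see that it contains $\alpha^2y_ay_b$ and $\alpha^2y_{\bar a}y_{\bar b}$.

Group the sets $S$ according to $S\setminus\{a,b,\bar a,\bar b\}$ and to the cardinalities of $S\cap\{a,b\}$ and $S\cap\{\bar a,\bar b\}$. If $S$ contains a whole pair, then $\varphi_S$ supplies the factor $\alpha^2$ needed for that pair. If $S$ contains exactly one element $c$ of $\{a,b\}$, the remaining coefficient is the value at $z=x_c$ of a fixed element of the local ring $O[z]/\bigl((z-x_a)(z-x_b)\bigr)$. The same holds for $\{\bar a,\bar b\}$. If $S$ contains one element of each pair, we use the tensor product over $O$ of these two rings, which is again local. In all cases, the sum over a group is an $O$-linear combination of products of the elements listed above.
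\end{proof}

\subsection{Proof of Theorem \ref{thm:fix}}
By Lemma \ref{lem:reg} and $\operatorname{res}\circ\,\sigma=\operatorname{res}$, the map $\operatorname{res}$ sends $\CC[\widetilde\calM]$ into $\calA_0$. Its image contains $\Gamma$. By \eqref{eq:prod}, the isotropic sets contribute $C_\bfn(f)$ to $\operatorname{res}M^+_\bfn(f)$, and the other sets contribute to $F_{|\bfn|-1}$. So the map is surjective by Proposition \ref{prop:gen}. It defines a closed embedding of $\calM$ into the fixed locus $\widetilde\calM^\sigma$.

Let $\mathcal U\subset\widetilde\calM$ be the open set where the $X_a$ are distinct and nonzero. By localization \cite[Section 5]{BFN18}, it is the quotient of $\operatorname{Spec}\mathcal D$ by the permutations in each color. A point of $\mathcal U^\sigma$ has a representative with $X_{\bar a}=-X_a$. No nontrivial permutation fixes these coordinates, so the representative is itself fixed by $\sigma$. This means that $Y_a^+Y^+_{\bar a}=\kappa_a$ for all $a$.

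Such a point lies in the image of $\calM$. Indeed, when the $x_a$ are distinct and nonzero, the $y_a$ with color in $I^+$ take arbitrary nonzero values on $\calM$, and $y_ay_{\bar a}=\kappa_a(x)$. Finally, $\calM$ is irreducible, because $\calA_0\subset\Diff$ is a domain. Its image is thus a closed irreducible subset of $\widetilde\calM^\sigma$ containing the nonempty open subset $\mathcal U^\sigma$. It is therefore an irreducible component.\qed

\end{document}
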